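\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\allowdisplaybreaks

\newcommand{\ii}{\mathrm{i}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\vol}{|\Lambda|}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\up}{\uparrow}
\newcommand{\dn}{\downarrow}
\newcommand{\OB}{\Omega_{\mathrm{BCS}}}
\newcommand{\Oq}{\Omega_{\mathrm{qf}}}
\newcommand{\pf}{\noindent\textbf{Proof:} }
\newcommand{\epf}{\hfill$\square$\medskip}

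\begin{document}
\title{The BCS Theory of Superconductivity Beyond the Reduced Hamiltonian:
A Rigorous Derivation in the Thin-Shell Regime}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider spin-$\frac12$ fermions in three dimensions which interact in a
shell of width $\omega$ around the Fermi surface, as in the theory of Bardeen,
Cooper and Schrieffer, but with all momentum conserving scattering processes
retained. For every integrable interaction we prove that quasi-free states
give the free energy density up to $O(\omega^{9/4})$, uniformly in the volume,
while the condensation energy is of order $\omega^2$. For a contact attraction
of any fixed strength we deduce the BCS free energy, pair correlations on
scales far beyond the coherence length, and the BCS quasi-particle spectrum.
The proof is built on the higher order fermionic estimate which Christiansen,
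Hainzl and Nam used for the correlation energy of the electron gas.
\end{abstract}

\tableofcontents

\section{Introduction}

In 1957 Bardeen, Cooper and Schrieffer (BCS) \cite{BCS} explained
superconductivity as a condensation of electron pairs. In their model the
exchange of phonons is replaced by an attraction between electrons whose
energies lie within the Debye energy $\omega$ of the Fermi level. To solve it
they discarded every scattering process except those between pairs of total
momentum zero. They then treated what is left, the \textit{reduced
Hamiltonian}, by means of quasi-free trial states. Gor'kov \cite{Gorkov,AGD}
reached the same equations from the local form of the interaction by
factorizing its four-point function. It is a basic problem of mathematical
physics to show that such approximations describe the many-body system from
which one started; see \cite{HS} for a discussion.

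\medskip

The reduced Hamiltonian is well understood. It couples pairs at arbitrary
distances with a strength inversely proportional to the volume, and so it is a
mean-field model. That the BCS solution is exact for it in the thermodynamic
limit was shown in the 1960s by Bogolubov \cite{Bog}, Bardeen and Rickayzen
\cite{BR}, Haag \cite{Haag} and Bogolubov Jr.\ \cite{BogJr}, among others. A
general theory of such models is given in \cite{BP}, and Bru, de Siqueira Pedra
and Rodrigues Alves \cite{BPA} obtained them as Kac limits of lattice models.
In all of these works the pairing interaction involves only zero or small pair
momenta by construction. Another line of research takes the BCS functional as
its starting point, and derives from it the phase transition \cite{HHSS} and
the Ginzburg--Landau theory \cite{FHSS}.

\medskip

The physical reason to trust the reduction is geometric. If four momenta lie
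in a thin shell, then a fixed sum or difference of two of them leaves little
phase space unless it is small. This singles out the Cooper, forward and
exchange channels. The observation underlies the perturbative renormalization
group of Feldman and Trubowitz \cite{FT} and Shankar \cite{Shankar}, and the
intrinsic $1/N$ expansion of Feldman, Magnen, Rivasseau and Trubowitz
\cite{FMRT}. Convergent expansions have been constructed in the normal phase,
for instance in \cite{DR}. Lehmann studied the model in which only the three
channels are kept \cite{Leh98}, and showed that the BCS configuration minimizes
the real part of the full effective action \cite{Leh00}. To our knowledge,
however, there has been no proof that the discarded terms are negligible in the
superconducting phase.

\medskip

For repulsive Fermi gases, non-perturbative control of correlations has
recently been obtained by treating pairs of fermions as approximate bosons
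\cite{BNPSS,CHN23,CHN24,BLPS}. In their work on the Gell-Mann--Brueckner
formula, Christiansen, Hainzl and Nam \cite[Section 2]{CHN23} used the
following device. A quartic operator is written as a sum of products of one
fermion and a cubic operator $\cC$, and $\cC^*\cC$ is bounded by
$\{\cC^*,\cC\}$, in which the terms of top degree cancel. They call this a
\textit{higher order fermionic estimate}. The same cancellation appears in
Erdahl's representability conditions \cite{Erdahl}, in the work of Hastings and
O'Donnell on the SYK model \cite{HO}, and in Christiansen's bound on two-body
density matrices \cite{Chr}.

\medskip

In this paper we use that device to justify BCS theory for the unreduced
Hamiltonian. The only small parameter is the ratio of the Debye energy to the
Fermi energy, which is indeed small in conventional superconductors. The
dimensionless coupling is fixed and arbitrary, and the estimates are uniform in
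the volume.

\medskip

The main new point is that the terms which survive in the anticommutator are
sums of squares of pair operators, one for each channel, weighted by the
available phase space. The geometric argument above thus becomes an
\textit{operator norm} bound, which needs no information about the state. This
matters because the shell carries no small parameter in the usual sense: a
finite fraction of its modes is excited, so that one cannot expand in the
number of excitations as in \cite{CHN23}.

\subsection{Main Results}

Let $\Lambda=[0,L]^3$ with periodic boundary conditions, and let
$\Lambda^*=\frac{2\pi}{L}\mathbb{Z}^3$. We use units in which the Fermi
momentum and the Fermi energy equal one. The \textit{Debye shell} and its
density of modes are
\begin{equation}
\cS=\{p\in\Lambda^*\mid|\xi_p|\le\omega\},\qquad \xi_p=|p|^2-1,\qquad
n=\frac{|\cS|}{\vol}.
\end{equation}
We assume throughout that
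\begin{equation}
0<\omega\le\omega_0,\qquad L\ge\omega^{-2},
\end{equation}
where $\omega_0$ is a small absolute constant. Then $n=2\nu\omega+O(\omega^2)$,
where $\nu=1/(4\pi^2)$ is the density of states per spin. The interaction
involves only the fields
\begin{equation}
\psi_\sigma(x)=\vol^{-\frac12}\sum_{p\in\cS}\ee^{\ii p\cdot x}c_{p\sigma},
\qquad\sigma\in\{\up,\dn\}.
\end{equation}
The remaining modes are free and decouple, so we omit them. On the fermionic
Fock space of the shell we consider
\begin{equation}
H=H_0+W,\qquad
H_0=\sum_{p\in\cS}\xi_p\left(c^*_{p\up}c_{p\up}+c^*_{p\dn}c_{p\dn}-1\right).
\end{equation}
We call $W$ \textit{admissible of strength $C_0$} if
\begin{equation}\label{eq:admissible}
W=\operatorname{Re}\int\!\!\int_\Lambda
\psi^{\sharp_1}_{\sigma_1}(x+r_1)\psi^{\sharp_2}_{\sigma_2}(x+r_2)
\psi^{\sharp_3}_{\sigma_3}(x+r_3)\psi^{\sharp_4}_{\sigma_4}(x+r_4)\,dx\,d\mu,
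\end{equation}
where each $\psi^\sharp$ is $\psi$ or $\psi^*$, and $\mu$ is a complex measure
of total variation at most $C_0$ on the shifts $r_j\in\Lambda$, the spins
$\sigma_j$ and the choices $\sharp_j$. This covers every integrable pair
potential and every contact interaction, with or without spin dependence.

For a state $\Gamma$ and a temperature $T\ge0$ we set
\begin{equation}
\cE(\Gamma)=\tr(H\Gamma)-TS(\Gamma),\qquad
\Omega=\frac1\vol\min_\Gamma\cE(\Gamma),\qquad
\Oq=\frac1\vol\min_{\Gamma\text{ quasi-free}}\cE(\Gamma),
\end{equation}
where $S(\Gamma)=-\tr\Gamma\log\Gamma$. Quasi-free states are the even states
obeying Wick's theorem \cite{BLS}. They need not conserve particle number or
momentum. Thus $\Oq$ is the minimum of the BCS functional, including its direct
and exchange terms.

\begin{thm}\label{thm:qf}
Let $W$ be admissible of strength $C_0$ and let $0\le T\le C_0\omega$. Then
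\[
0\le\Oq-\Omega\le C\omega^{\frac94}
\]
for a constant $C$ depending only on $C_0$.
\end{thm}

The model of \cite{BCS,Gorkov} is the contact attraction
\begin{equation}\label{eq:Wg}
W_g=-g\int_\Lambda\left(\psi_\up^*\psi_\up-\frac n2\right)
\left(\psi_\dn^*\psi_\dn-\frac n2\right)dx,\qquad g>0.
\end{equation}
The subtractions remove the Hartree shift of the half-filled shell, so that
$\xi_p$ is measured from the renormalized Fermi level. As
$\psi_\sigma^*\psi_\sigma-\frac n2=\frac12[\psi_\sigma^*,\psi_\sigma]$, this
interaction is admissible of strength $g$. Its quartic part is
\begin{equation}\label{eq:momentumform}
-\frac g\vol\sum_{q\in\Lambda^*}\ \sum_{p,\,q-p,\,p',\,q-p'\in\cS}
c^*_{p\up}c^*_{q-p\dn}c_{q-p'\dn}c_{p'\up},
\end{equation}
and the reduced Hamiltonian keeps the single term $q=0$. The BCS prediction is
\begin{equation}\label{eq:OBCS}
\OB=\min_{\Delta\ge0}\left\{\frac{\Delta^2}g
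-\nu\int_{-\omega}^\omega F_T(\xi^2+\Delta^2)\,d\xi\right\},\qquad
F_T(z)=2T\log\left(2\cosh\frac{\sqrt z}{2T}\right),
\end{equation}
with $F_0(z)=\sqrt z$. The minimizer is unique, and we denote it by $\Delta$.
If $T=\theta\omega$, then $D=\Delta/\omega$ and $\OB/\omega^2$ depend only on
$g$ and $\theta$.

We write $\langle\cdot\rangle$ for the Gibbs state of $H$. At $T=0$ this means
the normalized projection onto the ground states. Let $B=\psi_\dn\psi_\up$ be
the pair field, and let
$j_R(x)=\vol^{-1}\sum_{q\in\Lambda^*}\ee^{-R^2|q|^2+\ii q\cdot x}$ be the
periodic Gaussian probability density of width $R$.

\begin{thm}\label{thm:bcs}
Fix $g>0$ and $\theta\ge0$, and let $W=W_g$ and $T=\theta\omega$. Then
\[
|\Omega-\OB|\le C\omega^{\frac94},
\]
and for $\omega^{-1/2}\le R\le\omega^{-5/4}$
\[
\left|\int_\Lambda j_R(x)\langle B^*(x)B(0)\rangle\,dx-\frac{\Delta^2}{g^2}\right|
\le C\omega^2\left(\omega^{\frac18}+R\omega^{\frac54}\right),
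\]
for a constant $C$ depending only on $g$ and $\theta$.
\end{thm}

The last result concerns excitations. The \textit{spectral function} $\rho_p$
is the probability measure on $\mathbb R$ defined by
$\langle\{\ee^{\ii tH}c_{p\up}\ee^{-\ii tH},c^*_{p\up}\}\rangle
=\int\ee^{-\ii ty}d\rho_p(y)$. It is the distribution of the energy needed to
add or remove an electron.

\begin{thm}\label{thm:spectral}
In the setting of Theorem \ref{thm:bcs}, let $\epsilon(x)=\sqrt{x^2+D^2}$. For
every bounded continuous function $G$ on $[-1,1]\times\mathbb R$,
\[
\lim_{\omega\to0}\frac1{|\cS|}\sum_{p\in\cS}\int
G\left(\frac{\xi_p}\omega,\frac y\omega\right)d\rho_p(y)
=\frac12\int_{-1}^1\sum_\pm\frac12\left(1\pm\frac x{\epsilon(x)}\right)
G\big(x,\pm\epsilon(x)\big)\,dx,
\]
for any choice of $L=L(\omega)\ge\omega^{-2}$.
\end{thm}

We comment on these statements.

\medskip

\textbf{1.} The bounds hold for all $L\ge\omega^{-2}$, so the thermodynamic
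limit may be taken first. With $\lambda=g\nu$, the gap $\Delta$ is positive
exactly for $T<T_c$, where
\begin{equation}
\frac1\lambda=\int_0^\omega\frac{\tanh(\xi/2T_c)}{\xi}\,d\xi.
\end{equation}
At $T=0$ one has $\Delta=\omega/\sinh(1/\lambda)$, and Theorem \ref{thm:bcs}
gives the condensation energy found in \cite{BCS}:
\begin{equation}
\Omega-\Omega|_{g=0}=-\frac{2\nu\omega^2}{\ee^{2/\lambda}-1}+O(\omega^{\frac94}).
\end{equation}
The terms $q\ne0$ of \eqref{eq:momentumform} have the same coefficient as the
term $q=0$, and the obvious bound on their sum is of order $\vol\omega^2$. This
is as large as the effect to be computed.

\medskip

\textbf{2.} The coherence length is of order $\omega^{-1}$. Taking
$R=\omega^{-9/8}$ we see that for $T<T_c$ the pair field has the BCS amplitude
and stays coherent over a diverging number of coherence lengths. By Theorem
\ref{thm:spectral} the spectral weight concentrates on the two branches
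$\pm(\xi_p^2+\Delta^2)^{1/2}$, with the BCS coherence factors as weights. In
particular the fraction of the weight in $[-a\Delta,a\Delta]$ tends to zero for
$T<T_c$ and $a<1$.

\medskip

\textbf{3.} Some things are not proved here. The restriction of the interaction
to the shell is part of the model, as in \cite{BCS}; we do not derive it from
phonons or from an unrestricted potential. We do not prove off-diagonal
long-range order at fixed $\omega$, and Theorem \ref{thm:spectral} does not
exclude a small weight inside the gap. We do not expect the exponents to be
optimal.

\subsection{Overview of the Proof}

We first split the interaction into three collective channels and a remainder.
The remainder is small in norm, and the pair operators of the channels can be
replaced by their expectations. This leaves a one-body problem, which for $W_g$
can be solved.

Fourier coefficients are normalized as
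$\hat u_q=\vol^{-1/2}\int\ee^{-\ii q\cdot x}u(x)dx$. We write
$|A|^2=A^*A$, and $\|\cdot\|_1$, $\|\cdot\|_2$ for the trace and
Hilbert--Schmidt norms of operators. For functions $\|\cdot\|_2$ is the $L^2$
norm.

\subsubsection*{The Geometry of the Shell}

The phase space available to a pair of momentum $q\in\Lambda^*$ is
\begin{equation}
n(q)=\vol^{-1}|\{p\in\cS\mid p+q\in\cS\}|.
\end{equation}
Since $\cS=-\cS$, one may equally write $q-p$ in place of $p+q$. The following
facts are proved in Appendix \ref{app}.

\begin{lem}\label{lem:shell}
For $q\in\Lambda^*\setminus\{0\}$ it holds that
\[
n(q)\le\frac{\nu\omega^2}{|q|}+C\omega^2,\qquad
n-n(q)\ge\frac\nu4\min\{|q|,\omega\}.
\]
If $G$ is a function on $[-\omega,\omega]$, and $\|G\|_{\mathrm{BV}}$ is the sum
of $\sup|G|$ and the total variation of $G$, then
\[
\bigg|\frac1\vol\sum_{p\in\cS}G(\xi_p)-\nu\int_{-\omega}^\omega G(\xi)\,d\xi\bigg|
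\le C\omega^2\|G\|_{\mathrm{BV}}.
\]
\end{lem}

\subsubsection*{Majorana Form of the Interaction}

The three channels look alike when they are expressed in self-adjoint fields.
We define these by
\begin{equation}
\psi_\up=\frac{\gamma_1+\ii\gamma_2}{\sqrt2},\qquad
\psi_\dn=\frac{\gamma_3+\ii\gamma_4}{\sqrt2}.
\end{equation}
Let $P$ be the projection of $L^2(\Lambda)$ onto the momenta in $\cS$. Its
kernel $\chi(x-y)$ is real and even, with $\chi(0)=n$, and
$\{\gamma_i(x),\gamma_j(y)\}=\delta_{ij}\chi(x-y)$.

Let $\mathfrak k$ be the real Hilbert space of quadruples
$v=(v^1,\dots,v^4)$ of real functions in the range of $P$, and put
$\gamma(v)=\sum_i\int v^i(x)\gamma_i(x)dx$. Then
\begin{equation}
\dim\mathfrak k=4n\vol,\qquad\{\gamma(v),\gamma(v')\}=\langle v,v'\rangle,\qquad
\|\gamma(v)\|=\|v\|/\sqrt2.
\end{equation}
We fix an orthonormal basis $(f_a)$ of $\mathfrak k$. For a set of indices
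$I=\{a_1<\dots<a_d\}$ we write $\gamma_I=\gamma(f_{a_1})\cdots\gamma(f_{a_d})$.
A real linear combination of the $\gamma_I$ with $|I|=d$ is called a
\textit{real form of degree $d$}.

The antisymmetrized product $\gamma(v_1\wedge\dots\wedge v_d)$ of
$\gamma(v_1),\dots,\gamma(v_d)$ is such a form. It differs from the ordered
product by terms of degree $d-2,d-4,\dots$. On forms of degree $d$ we define
$\partial_aX=\gamma(f_a)X-(-1)^dX\gamma(f_a)$, so that
\begin{equation}\label{eq:contraction}
\partial_a\gamma(v_1\wedge\dots\wedge v_d)=\sum_{j=1}^d(-1)^{j-1}
\langle f_a,v_j\rangle\,
\gamma(v_1\wedge\dots\wedge\widehat{v_j}\wedge\dots\wedge v_d),
\end{equation}
where the hat marks an omitted factor.

For a real antisymmetric operator $K$ on $\mathfrak k$ we set
$Q(K)=\frac\ii2\sum_{a,b}K_{ab}\gamma(f_a)\gamma(f_b)$. This operator is
self-adjoint and $[Q(K),\gamma(v)]=\ii\gamma(Kv)$. Bringing $K$ to normal form
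gives
\begin{equation}\label{eq:normalform}
Q(K)=\sum_j\ii t_j\gamma(u_j)\gamma(u_j'),\qquad\sum_j|t_j|=\tfrac12\|K\|_1,
\end{equation}
with orthonormal $u_j,u_j'$, so $\|Q(K)\|\le\|K\|_1$. In particular
$H_0=Q(K_0)$ with $\|K_0\|\le\omega$.

Expanding \eqref{eq:admissible} in the fields $\gamma_i$ we find
\begin{equation}\label{eq:Wl}
W=\operatorname{Re}\sum_\ell\mu_\ell W_\ell,\qquad\sum_\ell|\mu_\ell|\le4C_0,\qquad
W_\ell=\int_\Lambda\gamma(v_1(x))\cdots\gamma(v_4(x))\,dx.
\end{equation}
Here $\ell=(i_j,r_j)_{j=1}^4$, and $v_j(x)\in\mathfrak k$ has the single
non-zero component $\chi(\cdot-x-r_j)$, in position $i_j$. We have taken the
measure to be finitely supported. This is no loss, since $W_\ell$ is continuous
in $\ell$ at fixed $L$, both $\Omega$ and $\Oq$ are norm continuous in $W$, and
no constant will depend on the support. Note that
\begin{equation}\label{eq:U}
\langle v_j(x),v_j(y)\rangle=\chi(x-y).
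\end{equation}
Equivalently, the map $U_jf=\int f(x)v_j(x)dx$ from $L^2(\Lambda;\mathbb R)$ to
$\mathfrak k$ satisfies $U_j^*U_j=P$.

\subsubsection*{The Collective Channels}

We use the real orthonormal basis of $L^2(\Lambda)$ formed by the constant and
the functions $\cos(q\cdot x)$, $\sin(q\cdot x)$, suitably normalized. For a
basis function $e$ we denote its frequency by $q_e$, and for an operator field
$A(x)$ we write $A(e)=\int e(x)A(x)dx$. Let $\mathcal B$ be the set of basis
functions with $|q_e|\le\omega^{1/2}$. The kernel
$J(x-y)=\sum_{e\in\mathcal B}e(x)e(y)$ of the corresponding projection is real
and even, and
\begin{equation}\label{eq:J}
\int_\Lambda J^2=J(0)=\frac{|\mathcal B|}\vol\le C\omega^{\frac32}.
\end{equation}
The \textit{pair operators} belonging to $\ell$ are the self-adjoint fields
$M_\ell^{jk}(x)=\ii\gamma(v_j(x)\wedge v_k(x))$ with $j<k$. Let $\mathcal P$ be
the set of the three partitions of $\{1,2,3,4\}$ into two pairs. The central
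estimate is the following.

\begin{thm}\label{thm:channels}
For every $\ell$ it holds that
\[
W_\ell=\sum_{\{jk|lm\}\in\mathcal P}\pm\sum_{e\in\mathcal B}
M_\ell^{jk}(e)M_\ell^{lm}(e)+Y_\ell+\cR_\ell,
\]
where $Y_\ell$ contains only terms of degree zero and two, and
$\|\cR_\ell\|\le C\vol\omega^{9/4}$ for an absolute constant $C$.
\end{thm}

\subsubsection*{Outline of the Paper}

Theorem \ref{thm:channels} is proved in Section \ref{sec:remainder}. In Section
\ref{sec:fluct} we show that the pair operators have small fluctuations in a
suitable near-minimizer, which gives Theorem \ref{thm:qf}. In Section
\ref{sec:onebody} we solve the quasi-free problem for $W_g$, with a stability
estimate, and obtain Theorem \ref{thm:bcs}. In Section \ref{sec:spectral} we
apply the cubic estimate once more, now to the equation of motion, and obtain
Theorem \ref{thm:spectral}.

\section{Estimation of the Non-Collective Terms}\label{sec:remainder}

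We define the remainder by
\begin{align}\label{eq:R}
\cR_\ell={}&\int_\Lambda\gamma(v_1(x)\wedge\dots\wedge v_4(x))\,dx\\
&-\sum_{\{jk|lm\}\in\mathcal P}\iint_{\Lambda^2}J(x-y)\,
\gamma(v_1(x_1)\wedge\dots\wedge v_4(x_4))\Big|_{x_j=x_k=x,\ x_l=x_m=y}dx\,dy.
\nonumber
\end{align}
Up to terms of degree zero and two, the first line is $W_\ell$, and each double
integral is $\pm\sum_{e\in\mathcal B}M_\ell^{jk}(e)M_\ell^{lm}(e)$. Theorem
\ref{thm:channels} therefore reduces to the following bound.

\begin{prop}\label{prop:R}
It holds that $\|\cR_\ell\|\le C\vol\omega^{9/4}$.
\end{prop}

\subsubsection*{An Identity for Cubic Forms}

We use the idea of \cite[Section 2]{CHN23} in an exact form. In that paper the
quartic terms of the anticommutator are bounded by the number of excitations.
Here we must keep them, since they carry the phase space factors.

\begin{lem}\label{lem:cubic}
If $\cC=\sum_{|I|=3}t_I\gamma_I$ is a real form of degree three, then
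\[
|\cC|^2=\frac12\sum_b|\partial_b\cC|^2-\frac14\sum_It_I^2.
\]
\end{lem}

\pf Let $|I|=|I'|=3$. We have $\partial_b\gamma_I=2\gamma(f_b)\gamma_I$ if
$b\in I$, and $\partial_b\gamma_I=0$ otherwise. As $\gamma(f_b)^2=\frac12$,
\[
\frac12\sum_b|\partial_b\cC|^2=\sum_{I,I'}|I\cap I'|\,t_It_{I'}\gamma_I^*\gamma_{I'},
\qquad|\cC|^2=\sum_{I,I'}t_It_{I'}\gamma_I^*\gamma_{I'}.
\]
Now $\gamma_I^*=-\gamma_I$, and $\gamma_I$ anticommutes with $\gamma_{I'}$ when
$|I\cap I'|$ is even. Such terms cancel in both sums on exchanging $I$ and
$I'$. The terms with $|I\cap I'|=1$ are the same in both. The difference comes
from $I=I'$, and equals $2\sum_It_I^2\gamma_I^*\gamma_I=\frac14\sum_It_I^2$.
\epf

\begin{lem}\label{lem:quartic}
If $\cR$ is a real form of degree four and $\Psi$ is a unit vector, then
\[
\langle\Psi,\cR\Psi\rangle^2\le\frac{\dim\mathfrak k}{64}
\sum_{a,b}\|\partial_b\partial_a\cR\,\Psi\|^2.
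\]
\end{lem}

\pf The operator $\cR$ is self-adjoint, and
$4\cR=\sum_a\gamma(f_a)\partial_a\cR$, as one checks on each $\gamma_I$. By the
Cauchy--Schwarz inequality,
\[
16\langle\Psi,\cR\Psi\rangle^2\le\frac{\dim\mathfrak k}2
\sum_a\|\partial_a\cR\,\Psi\|^2.
\]
Each $\partial_a\cR$ is a real form of degree three, so Lemma \ref{lem:cubic}
applies.
\epf

\subsubsection*{Proof of Proposition \ref{prop:R}}

By \eqref{eq:contraction}, $\partial_b\partial_a\cR_\ell$ is a signed sum of
twelve terms. They correspond to the ordered pairs $j\ne k$ such that $f_a$ is
contracted with $v_j$ and $f_b$ with $v_k$. The sign depends only on $(j,k)$,
so it is the same for the four integrals in \eqref{eq:R}. Fix $(j,k)$, let
$l<m$ be the two remaining indices, and put
\[
N(x,y)=\gamma(v_l(x)\wedge v_m(y)),\qquad\|N(x,y)\|\le\frac n2.
\]
One partition in $\mathcal P$ contains the pair $\{j,k\}$, and we combine it
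with the first line of \eqref{eq:R}. The term under consideration is then
$D^0_{ab}-D^1_{ab}-D^2_{ab}$, where
\begin{align*}
D^0_{ab}&=\int\langle f_a,v_j(x)\rangle\langle f_b,v_k(x)\rangle
\left(N(x,x)-\int J(x-y)N(y,y)\,dy\right)dx,\\
D^1_{ab}&=\iint\langle f_a,v_j(x)\rangle\langle f_b,v_k(y)\rangle
J(x-y)N(x,y)\,dx\,dy,
\end{align*}
and $D^2_{ab}$ is given by the last formula with $N(y,x)$ in place of $N(x,y)$.

Let $\Psi$ be a unit vector and $u(x)=N(x,x)\Psi$. The bracket in $D^0_{ab}$
removes the frequencies $|q|\le\omega^{1/2}$ from $u$. By \eqref{eq:U}, summing
over $a$ and $b$ produces the kernel $\chi(x-x')^2$, and
$\int\chi(x)^2\ee^{-\ii q\cdot x}dx=n(q)$. Hence Lemma \ref{lem:shell} gives
\begin{equation}\label{eq:D0}
\sum_{a,b}\|D^0_{ab}\Psi\|^2=\sum_{|q|>\omega^{1/2}}n(q)\|\hat u_q\|^2
\le C\omega^{\frac32}\int\|u(x)\|^2dx\le C\vol\omega^{\frac72}.
\end{equation}
The vectors $D^1_{ab}\Psi$ are the coordinates of the image of the function
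$J(x-y)N(x,y)\Psi$ under the contraction $U_j\otimes U_k$. So by \eqref{eq:J}
\begin{equation}
\sum_{a,b}\|D^1_{ab}\Psi\|^2\le\frac{n^2}4\iint J(x-y)^2dx\,dy
\le C\vol\omega^{\frac72},
\end{equation}
and the same holds for $D^2_{ab}$. Since $\dim\mathfrak k\le C\vol\omega$, Lemma
\ref{lem:quartic} yields
$\langle\Psi,\cR_\ell\Psi\rangle^2\le C\vol^2\omega^{9/2}$.
\epf

\section{Analysis of the Collective Fluctuations}\label{sec:fluct}

In this section constants depend only on $C_0$. We collect all the pair
operators into one finite family,
\begin{equation}
A_\alpha=|\mu_\ell|^{\frac12}M_\ell^{jk}(e),\qquad
\alpha=(\ell,j,k,e),\quad j<k,\quad e\in\mathcal B,
\end{equation}
and write $\Var_\Gamma(A)=\tr(A^2\Gamma)-(\tr A\Gamma)^2$. We prove the
following.

\begin{prop}\label{prop:fluct}
For $0<T\le C_0\omega$ there is an invertible state $\Gamma$ such that
\[
\cE(\Gamma)+\sum_\alpha\Var_\Gamma(A_\alpha)\le\vol\Omega+C\vol\omega^{\frac94}.
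\]
\end{prop}

The Gibbs state itself need not have small variances, because it averages over
the phase of the condensate. As in the approximating Hamiltonian method of
Bogolubov Jr.\ \cite{BogJr}, we add sources and average over them. The number
of sources is at least proportional to the volume, so we take them to be
Gaussian and integrate by parts, as is done for random field models
\cite{Chatterjee}.

\subsection{Estimates for the Pair Operators}

\begin{lem}\label{lem:pair}
For any basis function $e$ we have $M_\ell^{jk}(e)=Q(K)$ with
$\|K\|_2^2\le4n$. Moreover $A_\alpha=Q(K_\alpha)$, where
\[
\sum_\alpha K_\alpha^TK_\alpha\le\kappa:=C\omega^{\frac32},\qquad
\sum_\alpha\|K_\alpha\|_2^2\le C\vol\omega^{\frac52}.
\]
If $\Gamma$ is quasi-free, then $\Var_\Gamma(Q(K))\le\frac12\|K\|_2^2$ for every
real antisymmetric $K$.
\end{lem}

\pf We have $K=U_jeU_k^*-U_keU_j^*$, with $e$ acting by multiplication, and
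$\|U_jeU_k^*\|_2\le\|eP\|_2=\sqrt n$. Since $\sum_{e\in\mathcal B}e(x)^2=J(0)$,
\[
\sum_{e\in\mathcal B}\|(U_jeU_k^*-U_keU_j^*)v\|^2\le4J(0)\|v\|^2.
\]
Summing over $j<k$ and $\ell$ gives the operator bound, by \eqref{eq:Wl} and
\eqref{eq:J}. The next bound follows by taking the trace.

The matrix $G_{ab}=\tr(\gamma(f_a)\gamma(f_b)\Gamma)$ obeys $G\ge0$ and
$G+G^T=1$, so $0\le G\le1$. In a quasi-free state Wick's theorem gives
$\Var_\Gamma(Q(K))=\frac12\sum K_{ab}K_{cd}G_{ac}G_{bd}\le\frac12\|K\|_2^2$.
\epf

The smallness of $\kappa$ says that the pair operators, taken together, hardly
disturb a single fermion. We use this through the double commutator
\begin{equation}
\cL(X)=\sum_\alpha[A_\alpha,[X,A_\alpha]].
\end{equation}

\begin{lem}\label{lem:double}
It holds that $\|\cL(Q(K))\|\le\kappa\|K\|_1$ and
$\|\cL(H)\|\le C\vol\omega^{7/2}$.
\end{lem}

\pf Let $X=\gamma(u_1)\cdots\gamma(u_d)$. By the Leibniz rule $\cL(X)$ is a sum
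of $d^2$ terms. In $d$ of them one vector $u_j$ is replaced by
$\sum_\alpha K_\alpha^2u_j$. In the others two vectors $u_j,u_k$ are replaced by
$K_\alpha u_j,K_\alpha u_k$, and the result is summed over $\alpha$. Since
$\sum_\alpha\|K_\alpha u_j\|\|K_\alpha u_k\|\le\kappa\|u_j\|\|u_k\|$, we get
\[
\|\cL(X)\|\le d^2\kappa\prod_{j=1}^d\|\gamma(u_j)\|.
\]
With \eqref{eq:normalform} this proves the first claim, and so
$\|\cL(H_0)\|\le\kappa\omega\dim\mathfrak k$. With \eqref{eq:Wl} it gives
$\|\cL(W)\|\le16C_0\kappa n^2\vol$.
\epf

\subsection{Random Sources}

Consider the Gibbs state of a Hamiltonian $\tilde H$ with eigenvalues $E_j$, and
let $w_j$ be the Gibbs weights. To an operator $A$ with matrix elements
$A_{jk}$ in the eigenbasis we associate the measure
\begin{equation}\label{eq:rho}
\rho_A=\sum_{j,k}(w_j+w_k)|A_{jk}|^2\delta_{E_k-E_j}.
\end{equation}
As $w_j-w_k=(w_j+w_k)\tanh((E_k-E_j)/2T)$, we have
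\begin{equation}\label{eq:sumrule}
\int y\tanh\frac y{2T}\,d\rho_A(y)=\big\langle[[A,\tilde H],A^*]\big\rangle.
\end{equation}
This remains true at $T=0$ if $\tanh(y/2T)$ is read as the sign of $y$. We
recall an inequality of Harris \cite{Harris}; see also \cite{FB}.

\begin{lem}\label{lem:harris}
Let $T>0$ and $A=A^*$. Let $\chi_A$ be the derivative at $h=0$ of the
expectation of $A$ in the Gibbs state of $\tilde H-hA$. Then $\chi_A$ and
$c_A=\langle[A,[\tilde H,A]]\rangle$ are non-negative, and
\[
\Var(A)\le T\chi_A+\tfrac12\sqrt{\chi_Ac_A}.
\]
\end{lem}

\pf We may assume $\langle A\rangle=0$. Then $\int d\rho_A=2\Var(A)$, the
Duhamel formula gives $\chi_A=\int y^{-1}\tanh(y/2T)\,d\rho_A$, and $c_A$ is
given by \eqref{eq:sumrule}. Integrate the inequality
$1\le x^{-1}\tanh x+|\tanh x|$ with $x=y/2T$ against $\rho_A$, and apply the
Cauchy--Schwarz inequality to the last term.
\epf

\noindent\textbf{Proof of Proposition \ref{prop:fluct}:} Let $h_\alpha$ be
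independent centered Gaussian variables of variance $\omega$, and put
$K_h=\sum_\alpha h_\alpha K_\alpha$. By Lemma \ref{lem:pair},
\begin{equation}\label{eq:sourcecost}
\mathbb E\|K_h\|_1\le\Big(\dim\mathfrak k\cdot\omega\sum_\alpha\|K_\alpha\|_2^2\Big)^{\frac12}
\le C\vol\omega^{\frac94}.
\end{equation}
Let $\Gamma_h$ be the Gibbs state of $H_h=H-Q(K_h)$. By the Gibbs variational
principle
\begin{equation}\label{eq:almostmin}
\cE(\Gamma_h)\le\vol\Omega+2\|K_h\|_1.
\end{equation}
Denote by $\chi_\alpha$ and $c_\alpha$ the quantities of Lemma \ref{lem:harris}
for $A_\alpha$ and $H_h$. Since
$\chi_\alpha=\partial_{h_\alpha}\tr(A_\alpha\Gamma_h)$, Gaussian integration by
parts gives
\[
\mathbb E\sum_\alpha\chi_\alpha=\omega^{-1}\,\mathbb E\tr(Q(K_h)\Gamma_h)
\le C\vol\omega^{\frac54}.
\]
By Lemma \ref{lem:double} and \eqref{eq:sourcecost},
\[
\mathbb E\sum_\alpha c_\alpha\le\|\cL(H)\|+\kappa\,\mathbb E\|K_h\|_1
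\le C\vol\omega^{\frac72}.
\]
Lemma \ref{lem:harris} and the Cauchy--Schwarz inequality now yield
\[
\mathbb E\sum_\alpha\Var_{\Gamma_h}(A_\alpha)
\le C\vol\left(T\omega^{\frac54}+\omega^{\frac{19}8}\right)\le C\vol\omega^{\frac94}.
\]
Together with \eqref{eq:sourcecost} and \eqref{eq:almostmin}, this shows that
the claimed bound holds for $\Gamma_h$ on average. Hence it holds for some $h$.
\epf

\subsubsection*{Conclusion of Theorem \ref{thm:qf}}

Clearly $\Omega\le\Oq$. Both are continuous in $T$ at fixed $L$, so we may
assume $T>0$. Take $\Gamma$ from Proposition \ref{prop:fluct}, and let
$\Gamma'$ be the quasi-free state with the same two-point function \cite{BLS}.
It is invertible, and $\log\Gamma'$ contains only terms of degree zero and two.
So $S(\Gamma')-S(\Gamma)$ is a relative entropy, and it is non-negative.

The two states give the same expectation to $H_0$, to each $Y_\ell$ and to each
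$M_\ell^{jk}(e)$. In any state,
$|\langle AA'\rangle-\langle A\rangle\langle A'\rangle|
\le\frac12(\Var A+\Var A')$ for self-adjoint $A,A'$. Theorem
\ref{thm:channels} therefore implies
\[
\cE(\Gamma')\le\cE(\Gamma)
+\frac12\sum_\alpha\big(\Var_\Gamma(A_\alpha)+\Var_{\Gamma'}(A_\alpha)\big)
+2\sum_\ell|\mu_\ell|\|\cR_\ell\|.
\]
By Lemma \ref{lem:pair} the variances in $\Gamma'$ sum to at most
$C\vol\omega^{5/2}$. We conclude that
$\vol\Oq\le\cE(\Gamma')\le\vol\Omega+C\vol\omega^{9/4}$.
\epf

\section{Analysis of the BCS Functional}\label{sec:onebody}

From now on $W=W_g$ and $T=\theta\omega$, and the constants $c,C>0$ depend on
$g$ and $\theta$. For $i\ne j$ let $M_{ij}(x)=\ii\gamma_i(x)\gamma_j(x)$, which
has norm $n/2$. Since $\psi_\up^*\psi_\up-\frac n2=M_{12}$ and
$\psi_\dn^*\psi_\dn-\frac n2=M_{34}$,
\begin{equation}
W_g=-g\int M_{12}M_{34}\,dx=g\int\gamma_1\gamma_2\gamma_3\gamma_4\,dx.
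\end{equation}
We introduce the pseudospin and spin densities (cf.\ \cite{YZ})
\begin{equation}\label{eq:etas}
\begin{aligned}
\eta_1&=-\tfrac12(M_{14}+M_{23}),&\eta_2&=-\tfrac12(M_{13}+M_{42}),&
\eta_3&=\tfrac12(M_{12}+M_{34}),\\
s_1&=\tfrac12(M_{14}-M_{23}),&s_2&=\tfrac12(M_{13}-M_{42}),&
s_3&=\tfrac12(M_{12}-M_{34}).
\end{aligned}
\end{equation}
Then $B=\eta_1-\ii\eta_2$, $\psi_\up^*\psi_\dn=s_1-\ii s_2$ and
$2s_3=\psi_\up^*\psi_\up-\psi_\dn^*\psi_\dn$. To a state $\Gamma$ we associate
the $\mathbb R^3$-valued fields $\phi(x)=g\tr(\eta(x)\Gamma)$ and
$\zeta(x)=g\tr(s(x)\Gamma)$, which are bounded by $C\omega$. We also set
\begin{equation}
u=|\phi|^2-\Delta^2,\qquad\bar u=\frac1\vol\int u\,dx,\qquad
\mathcal G=\sum_q\min\{1,|q|/\omega\}|\hat\phi_q|^2.
\end{equation}
The main result of this section is a stability estimate.

\begin{thm}\label{thm:stability}
Every quasi-free state satisfies
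\[
\cE(\Gamma)\ge\vol\OB+c\left(\mathcal G+\|\phi_3\|_2^2+\|\zeta\|_2^2
+\vol\omega^{-2}\bar u^2\right)-C\vol\omega^3.
\]
Moreover $\Oq\le\OB+C\omega^3$.
\end{thm}

\subsection{Reduction to a One-Body Problem}

We first record some properties of \eqref{eq:OBCS}. We have
$F_T(z)=\omega F_\theta(z/\omega^2)$, and for $\theta>0$
\begin{equation}\label{eq:series}
F_\theta'(z)=\frac{\tanh(\sqrt z/2\theta)}{2\sqrt z}
=2\theta\sum_{k\ge0}\frac1{z+\pi^2\theta^2(2k+1)^2}.
\end{equation}
So for every $\theta\ge0$ the function $F_\theta''$ is negative and bounded away
from zero on bounded subsets of $(0,\infty)$. The expression minimized in
\eqref{eq:OBCS} is thus strictly convex in $\Delta^2$. Its unique minimizer
obeys
\begin{equation}\label{eq:gap}
z_0:=\frac1g-\nu\int_{-\omega}^\omega b(\xi)\,d\xi\ge0,\qquad z_0\Delta=0,
\qquad\text{where }b(\xi)=F_T'(\xi^2+\Delta^2).
\end{equation}
If $\theta=0$ this forces $D>0$. In all cases $b$ is even, decreasing in
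$|\xi|$, and $c\omega^{-1}\le b\le C\omega^{-1}$.

The Nambu field $\Psi=(\psi_\up,\psi_\dn^*)$ is a fermion field over
$PL^2(\Lambda)\otimes\mathbb C^2$, with modes $c_{p\up}$ and $c^*_{-p\dn}$. Let
$d\Gamma$ denote the associated second quantization, $\tau_i$ the Pauli
matrices, and $\xi$ the Fourier multiplier $\xi_p$. Then
$\eta_i=\frac12\Psi^*\tau_i\Psi$ and $H_0=d\Gamma(\xi\tau_3)$, so
\[
H_0-2\int\phi\cdot\eta\,dx=d\Gamma(h_\phi),\qquad
h_\phi=\xi\tau_3-\Phi,\qquad\Phi=P(\phi\cdot\tau)P.
\]
As $\tr h_\phi=0$, the free energy of $d\Gamma(h_\phi)$ is
$-\frac12\tr F_T(h_\phi^2)$. We define
\begin{equation}
\mathcal F(\phi)=\frac1g\|\phi\|_2^2-\frac12\tr F_T(h_\phi^2).
\end{equation}
For the constant field $\phi_*=(\Delta,0,0)$, Lemma \ref{lem:shell} gives
\begin{equation}\label{eq:Fstar}
\mathcal F(\phi_*)=\frac{\vol\Delta^2}g-\sum_{p\in\cS}F_T(\xi_p^2+\Delta^2)
=\vol\OB+O(\vol\omega^3).
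\end{equation}

\begin{prop}\label{prop:reduction}
Every quasi-free state satisfies
$\cE(\Gamma)\ge\mathcal F(\phi)+g^{-1}\|\zeta\|_2^2$. Moreover
$\vol\Oq\le\mathcal F(\phi_*)$.
\end{prop}

\pf By Wick's theorem the expectation of $\gamma_1\gamma_2\gamma_3\gamma_4$ in
a quasi-free state is
\[
-\langle M_{12}\rangle_\Gamma\langle M_{34}\rangle_\Gamma
-\langle M_{13}\rangle_\Gamma\langle M_{42}\rangle_\Gamma
-\langle M_{14}\rangle_\Gamma\langle M_{23}\rangle_\Gamma
=g^{-2}\left(|\zeta|^2-|\phi|^2\right).
\]
Hence, for any field $\phi'$,
\[
\cE(\Gamma)=\tr\big(d\Gamma(h_{\phi'})\Gamma\big)-TS(\Gamma)
+\frac1g\left(\|\phi'\|_2^2-\|\phi-\phi'\|_2^2+\|\zeta\|_2^2\right).
\]
Taking $\phi'=\phi$ gives the first claim. For the second, take $\phi'=\phi_*$
and let $\Gamma$ be the Gibbs state of
$d\Gamma(h_{\phi_*})=H_0-\Delta\int(B+B^*)$. It is quasi-free and invariant
under spin rotations, so $\zeta=0$.
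\epf

\subsection{Stability of the Constant Field}

The use of concavity in $h_\phi^2$ goes back to the analysis of the attractive
Hubbard model by Bach, Lieb and Solovej \cite{BLS}; compare also \cite{Leh00}.
We need a quantitative version.

\begin{prop}\label{prop:classical}
If $\phi$ is the field of any state, then
\[
\mathcal F(\phi)\ge\mathcal F(\phi_*)
+c\left(\mathcal G+\|\phi_3\|_2^2+\vol\omega^{-2}\bar u^2\right)-C\vol\omega^3.
\]
\end{prop}

\pf The spectra of $h_\phi^2$ and of $E^2:=\xi^2+\Delta^2$ lie in
$[0,C\omega^2]$. For $z$ in the first and $z'$ in the second,
\[
F_T(z)\le F_T(z')+F_T'(z')(z-z')-c\omega^{-3}(z-z')^2.
\]
We multiply by the squared overlaps of the eigenvectors and sum. This is
Klein's inequality, and it gives
\begin{equation}\label{eq:klein}
\tr F_T(h_\phi^2)\le\tr F_T(E^2)+\tr\big(b(\xi)(h_\phi^2-E^2)\big)
-c\omega^{-3}\|h_\phi^2-E^2\|_2^2.
\end{equation}
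Since $(\phi\cdot\tau)^2=|\phi|^2$, we have $h_\phi^2-E^2=A-Z$ with
\[
A=PuP-\{\xi\tau_3,\Phi\},\qquad Z=P(\phi\cdot\tau)(1-P)(\phi\cdot\tau)P.
\]
Here $0\le Z\le C\omega^2$, and by Lemma \ref{lem:shell}
\begin{equation}\label{eq:trZ}
\tr Z=2\sum_q(n-n(q))|\hat\phi_q|^2\ge c\,\omega\,\mathcal G.
\end{equation}
Let $\bar\phi_3$ be the mean of $\phi_3$. Using that $b$ is even, Lemma
\ref{lem:shell} also gives
\[
\frac12\tr(b(\xi)A)=\bar u\sum_{p\in\cS}b(\xi_p)
-2\bar\phi_3\sum_{p\in\cS}\xi_pb(\xi_p)
=\vol\left(\frac1g-z_0\right)\bar u+O(\vol\omega^3).
\]
By \eqref{eq:gap} we have $z_0\bar u=z_0\vol^{-1}\|\phi\|_2^2\ge0$. Inserting
this in \eqref{eq:klein} we obtain
\[
\mathcal F(\phi)-\mathcal F(\phi_*)\ge c\omega^{-1}\tr Z
+c\omega^{-3}\|A-Z\|_2^2-C\vol\omega^3.
\]
Now $\|A-Z\|_2^2\ge\frac12\|A\|_2^2-C\omega^2\tr Z$. After decreasing the
constant in the second term, we get from \eqref{eq:trZ}
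\begin{equation}\label{eq:GA}
\mathcal F(\phi)-\mathcal F(\phi_*)\ge c\,\mathcal G+c\omega^{-3}\|A\|_2^2
-C\vol\omega^3.
\end{equation}

It remains to bound $\|A\|_2$ from below. The component of $A$ along the
identity of $\mathbb C^2$ is $PuP-\{\xi,P\phi_3P\}$, so
\[
\|A\|_2^2\ge\frac2\vol\sum_q\ \sum_{p,\,p+q\in\cS}
\big|\hat u_q-(\xi_p+\xi_{p+q})\hat\phi_{3,q}\big|^2.
\]
Let $|q|\le\omega/30$, so that $|\xi_{p+q}-\xi_p|\le\omega/10$ for $p\in\cS$. By
Lemma \ref{lem:shell}, each of the two sets
$\{p\mid\omega/2\le\pm\xi_p\le3\omega/4\}$ has at least $c\vol\omega$ points. On
them $p+q\in\cS$, and $t_\pm=\xi_p+\xi_{p+q}$ satisfies
$\frac9{10}\omega\le\pm t_\pm\le2\omega$. For any such $t_+$ and $t_-$,
\[
|\hat u_q-t_+\hat\phi_{3,q}|^2+|\hat u_q-t_-\hat\phi_{3,q}|^2
\ge c\left(|\hat u_q|^2+\omega^2|\hat\phi_{3,q}|^2\right).
\]
Indeed, the left side is at least $\frac12(t_+-t_-)^2|\hat\phi_{3,q}|^2$, and it
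then controls $|\hat u_q|^2$ by the triangle inequality. Pairing points of the
two sets and using $|\hat u_0|^2=\vol\bar u^2$, we find
\[
\omega^{-3}\|A\|_2^2\ge c\vol\omega^{-2}\bar u^2
+c\sum_{|q|\le\omega/30}|\hat\phi_{3,q}|^2.
\]
The other modes of $\phi_3$ are bounded by $30\,\mathcal G$, so the claim
follows from \eqref{eq:GA}.
\epf

Propositions \ref{prop:reduction} and \ref{prop:classical}, together with
\eqref{eq:Fstar}, prove Theorem \ref{thm:stability}.

\subsection{Correlations in the Gibbs State}

For a self-adjoint field $A$ we define
\begin{equation}
X_R[A]=\iint j_R(x-y)A(x)A(y)\,dx\,dy=\sum_e\ee^{-R^2|q_e|^2}A(e)^2,
\end{equation}
where the sum is over all basis functions. If $A$ is one of the fields
\eqref{eq:etas}, then $X_R[A]$ is admissible with a strength independent of
$R$, because $j_R$ is a probability density. So Theorem \ref{thm:qf} applies to
perturbations of $H$ by these operators.

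\begin{prop}\label{prop:correlations}
Let $\omega^{-1/2}\le R\le\omega^{-5/4}$, and let $X$ be one of the operators
\[
X_R[\eta_1]+X_R[\eta_2]-\vol\Delta^2/g^2,\qquad X_R[\eta_3],\qquad
\sum_{i=1}^3X_R[s_i].
\]
Then in the Gibbs state
$|\langle X\rangle|\le C\vol\omega^2(\omega^{1/8}+R\omega^{5/4})$.
\end{prop}

\pf Let first $\Gamma$ be quasi-free, and let $A$ be one of the fields
\eqref{eq:etas}. Then $\Var_\Gamma(A(e))\le Cn$ by Lemma \ref{lem:pair}. Since
$\omega^{-1/2}\le R\le L$,
\begin{equation}\label{eq:gaussiansum}
n\sum_e\ee^{-R^2|q_e|^2}\le Cn\vol R^{-3}\le C\vol\omega^{\frac52}.
\end{equation}
Up to an error of this order, we may therefore replace each field in $X$ by its
expectation. As $1-\ee^{-R^2|q|^2}\le(1+R\omega)\min\{1,|q|/\omega\}$, this gives
\[
|\tr(X\Gamma)|\le C\left(\vol|\bar u|+\|\phi_3\|_2^2+\|\zeta\|_2^2
+(1+R\omega)\mathcal G\right)+C\vol\omega^{\frac52}.
\]
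Put $t=c_1\min\{\omega^{1/8},(R\omega)^{-1}\}$. Then $t(1+R\omega)\le2c_1$ and
$t|\bar u|\le c_1(\omega^{-2}\bar u^2+\omega^{9/4})$. If $c_1=c_1(g,\theta)$ is
small enough, Theorem \ref{thm:stability} shows that
\begin{equation}\label{eq:perturbed}
\cE(\Gamma)\pm t\tr(X\Gamma)\ge\vol\OB-C\vol\omega^{\frac94}
\end{equation}
for all quasi-free $\Gamma$. By Theorem \ref{thm:qf} for $H\pm tX$, the same
bound holds for all states, with a larger $C$. The Gibbs state of $H$ has $\cE=\vol\Omega\le\vol\OB+C\vol\omega^3$, so
$t|\langle X\rangle|\le C\vol\omega^{9/4}$.
\epf

\subsubsection*{Conclusion of Theorem \ref{thm:bcs}}

Theorem \ref{thm:stability} gives $|\Oq-\OB|\le C\omega^3$, so the first claim
follows from Theorem \ref{thm:qf}. For the second we use $B=\eta_1-\ii\eta_2$ to
write
\[
\iint j_R(x-y)B^*(x)B(y)\,dx\,dy=X_R[\eta_1]+X_R[\eta_2]
-\ii\sum_e\ee^{-R^2|q_e|^2}[\eta_1(e),\eta_2(e)].
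\]
The commutator $[Q(K),Q(K')]=\ii Q([K,K'])$ has norm at most
$2\|K\|_2\|K'\|_2$. By Lemma \ref{lem:pair} and \eqref{eq:gaussiansum}, the last
sum is thus $O(\vol\omega^{5/2})$ in norm. The claim follows from Proposition
\ref{prop:correlations} and the translation invariance of the Gibbs state.
\epf

\section{Analysis of the Spectral Function}\label{sec:spectral}

Let $m_\omega$ be the probability measure on $[-1,1]\times\mathbb R$ such that
$\int G\,dm_\omega$ is the expression under the limit in Theorem
\ref{thm:spectral}. We denote its variables by $(x,y)$. By Lemma
\ref{lem:shell} its first marginal converges to $\frac12dx$. Put
\begin{equation}
\Theta(z)=2zF_\theta'(z)=\sqrt z\tanh\frac{\sqrt z}{2\theta},\qquad
\beta(x)=\Theta'(\epsilon(x)^2),
\end{equation}
with $\Theta(z)=\sqrt z$ for $\theta=0$. By \eqref{eq:series}, $\Theta$ is
strictly increasing and strictly concave. Since $\theta>0$ or $D>0$, the
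function $\beta$ is continuous, even and strictly positive on $[-1,1]$. We will
identify the limit of $m_\omega$ from three sum rules.

\begin{prop}\label{prop:sumrules}
Let $G$ be continuous on $[-1,1]$. As $\omega\to0$,
\begin{align}
\lim\int\Theta(y^2)\,dm_\omega&=\frac12\int_{-1}^1\Theta(\epsilon(x)^2)\,dx,
\label{eq:SR1}\\
\lim\int G(x)\,y\,dm_\omega&=\frac12\int_{-1}^1G(x)\,x\,dx,\label{eq:SR2}\\
\limsup\int\beta(x)\,y^2\,dm_\omega&\le\frac12\int_{-1}^1\beta(x)\epsilon(x)^2\,dx.
\label{eq:SR3}
\end{align}
\end{prop}

In the notation \eqref{eq:rho} we have $\rho_p=\rho_{c_{p\up}}$. The equation of
motion is
\begin{equation}
[c_{p\up},H]=\xi_pc_{p\up}+Z_p,\qquad
Z_p=-g\vol^{-\frac12}\int\ee^{-\ii p\cdot x}\psi_\up(x)M_{34}(x)\,dx.
\end{equation}
Below we take $R=\omega^{-1/2}$, so that the bound in Proposition
\ref{prop:correlations} is $C\vol\omega^{17/8}$. We also use that the Gibbs
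state is invariant under exchange of the two spins.

\subsubsection*{Proof of \eqref{eq:SR1}}

We have $\sum_p[Z_p,c^*_{p\up}]=-2W_g$. So \eqref{eq:sumrule} gives a sum rule
of Galitskii--Migdal type \cite{GM},
\begin{equation}\label{eq:GM}
\int\Theta(y^2)\,dm_\omega=-\frac{\langle H_0+2W_g\rangle}{|\cS|\,\omega}.
\end{equation}
For $|t|<\frac12$ let $\vol\omega^2f_\omega(t)$ be the free energy of
$H+t(H_0+2W_g)$ at temperature $T$. This Hamiltonian is $(1+t)(H_0+W_{g'})$ with
$g'=g(1+2t)/(1+t)$. By Theorem \ref{thm:bcs} with the parameters $g'$ and
$\theta/(1+t)$, the functions $f_\omega$ converge pointwise to
\[
f(t)=\min_{d\ge0}\left\{\frac{(1+t)^2d^2}{(1+2t)g}
-\nu\int_{-1}^1F_\theta\big((1+t)^2(x^2+d^2)\big)\,dx\right\}.
\]
The minimizers are bounded for $t$ near zero, and at $t=0$ the only one is
$d=D$. The expression in braces and its $t$-derivative are jointly continuous.
Hence $f$ is differentiable at zero, with
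$f'(0)=-\nu\int_{-1}^1\Theta(\epsilon(x)^2)dx$. By the variational principle,
\[
f_\omega(t)\le f_\omega(0)+t\,\frac{\langle H_0+2W_g\rangle}{\vol\omega^2}.
\]
Letting first $\omega\to0$ and then $t\to0$ from both sides, we see that the
last fraction converges to $f'(0)$. As $|\cS|/(\vol\omega)\to2\nu$, the claim
follows from \eqref{eq:GM}.
\epf

\subsubsection*{Proof of \eqref{eq:SR2}}

The first moment of $\rho_p$ is $\xi_p+\langle\{Z_p,c^*_{p\up}\}\rangle$, and
\begin{equation}\label{eq:first}
\langle\{Z_p,c^*_{p\up}\}\rangle=-\frac g\vol\int\langle M_{34}\rangle\,dx
=-\frac g\vol\int\langle\eta_3\rangle\,dx=O(\omega^{\frac{17}{16}}).
\end{equation}
In the last step we used $(\int\eta_3)^2\le\vol X_R[\eta_3]$ and Proposition
\ref{prop:correlations}.
\epf

\subsubsection*{Proof of \eqref{eq:SR3}}

By \eqref{eq:first} the second moment of $\rho_p$ is
$\xi_p^2+\langle\{Z_p,Z_p^*\}\rangle+o(\omega^2)$, uniformly in $p$. With
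$\beta_p=\beta(\xi_p/\omega)$ it thus suffices to show that
\begin{equation}\label{eq:second}
\sum_{p\in\cS}\beta_p\langle\{Z_p,Z_p^*\}\rangle
\le\Delta^2\sum_{p\in\cS}\beta_p+o(\vol\omega^3).
\end{equation}
The left side is unchanged if the plane waves are replaced by a real
orthonormal eigenbasis $(\varphi_a)$ of $\xi$ in $PL^2(\Lambda)$, with the
corresponding weights $\beta_a$. Then $Z_p$ is replaced by
$(\cC_a+\ii\cC_a')/\sqrt2$, where
\[
\cC_a=g\int\varphi_a\gamma_2\gamma_3\gamma_4\,dx,\qquad
\cC_a'=-g\int\varphi_a\gamma_1\gamma_3\gamma_4\,dx.
\]
These are real forms of degree three, and so they are skew-adjoint. The
anticommutator therefore becomes $|\cC_a|^2+|\cC_a'|^2$. By Lemma
\ref{lem:cubic},
\[
|\cC_a|^2+|\cC_a'|^2\le\frac{g^2}2\sum_M\sum_{a'}
\left(\int\varphi_a\varphi_{a'}M\,dx\right)^2,
\]
where $M$ runs through the list $M_{34},M_{42},M_{23},M_{34},M_{14},M_{13}$. As
in \eqref{eq:D0},
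\[
\sum_{a,a'}\beta_a\left(\int\varphi_a\varphi_{a'}M\,dx\right)^2
=\sum_qn_\beta(q)|\hat M_q|^2,\qquad
n_\beta(q)=\frac1\vol\sum_{p,\,p+q\in\cS}\beta_p.
\]
We have $n_\beta(q)\le n_\beta(0)\le C\omega$. For $|q|>\omega^{3/4}$, Lemma
\ref{lem:shell} gives $n_\beta(q)\le C\omega^{5/4}$, while for
$|q|\le\omega^{3/4}$ we have $1-\ee^{-R^2|q|^2}\le\omega^{1/2}$. So
$n_\beta(q)\le n_\beta(0)\ee^{-R^2|q|^2}+C\omega^{5/4}$ for all $q$, whence
\[
\sum_qn_\beta(q)|\hat M_q|^2\le n_\beta(0)X_R[M]+C\vol\omega^{\frac{13}4}.
\]
By spin symmetry $\langle X_R[M_{34}]\rangle=\langle X_R[M_{12}]\rangle$. From
\eqref{eq:etas} and Proposition \ref{prop:correlations} we then get
\[
\frac12\sum_M\langle X_R[M]\rangle
=\sum_{i=1}^3\big\langle X_R[\eta_i]+X_R[s_i]\big\rangle
=\frac{\vol\Delta^2}{g^2}+O(\vol\omega^{\frac{17}8}).
\]
This proves \eqref{eq:second}.
\epf

\subsubsection*{Conclusion of Theorem \ref{thm:spectral}}

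By \eqref{eq:SR3} the second moments of $m_\omega$ stay bounded as
$\omega\to0$. The measures are therefore tight, and $y$ is uniformly integrable.
Let $m$ be a weak limit point. By strict concavity the continuous function
\[
\Theta(\epsilon(x)^2)+\beta(x)\left(y^2-\epsilon(x)^2\right)-\Theta(y^2)
\]
is non-negative, and it vanishes only for $y=\pm\epsilon(x)$. By \eqref{eq:SR1}
and \eqref{eq:SR3} its integral against $m_\omega$ tends to zero. So $m$ is
supported on the two curves $y=\pm\epsilon(x)$. Its first marginal is
$\frac12dx$, and by \eqref{eq:SR2} the conditional mean of $y$ given $x$ equals
$x$. The weights of the two curves must then be
$\frac12(1\pm x/\epsilon(x))$. This determines $m$ and completes the proof.
\epf

\appendix

\section{Lattice Sums over the Debye Shell}\label{app}

We prove Lemma \ref{lem:shell}. Let $\mathcal A\subset\mathbb R^3$ be a bounded
set whose boundary is contained in at most four spheres of radius at most $2$.
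The lattice cells which meet the boundary have total volume $O(L^{-1})$, so
\begin{equation}\label{eq:count}
\frac{|\mathcal A\cap\Lambda^*|}\vol
=\frac{\operatorname{vol}(\mathcal A)}{(2\pi)^3}+O(\omega^2).
\end{equation}
The image of $(2\pi)^{-3}dp$ under $p\mapsto\xi_p$ is $\nu\sqrt{1+\xi}\,d\xi$.
Hence for every interval $I\subset[-\omega,\omega]$
\[
\vol^{-1}|\{p\in\Lambda^*\mid\xi_p\in I\}|=\nu|I|+O(\omega^2).
\]
Integration by parts gives the last claim of the lemma. In particular
$n=2\nu\omega+O(\omega^2)$.

For $q\ne0$ we use the coordinates $\xi=\xi_p$ and $\xi'=\xi_{p+q}$, together
with the azimuthal angle around $q$. After integration over the angle the volume
element is $\frac\pi{2|q|}d\xi\,d\xi'$. The set where $|\xi|,|\xi'|\le\omega$
thus has volume at most $2\pi\omega^2/|q|$, and \eqref{eq:count} gives the bound
on $n(q)$.

If $\omega_0$ is small, it follows that $n-n(q)\ge\nu\omega/2$ for
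$|q|\ge\omega$. Now $\vol(n-n(q))$ counts the points $p\in\cS$ with
$p+q\notin\cS$, so $n-n(q)$ is subadditive in $q$. For $0<|q|<\omega$ we take
$k=\lceil\omega/|q|\rceil\le2\omega/|q|$ and find
\[
n-n(q)\ge\frac{n-n(kq)}k\ge\frac{\nu|q|}4.
\]
\epf

\end{document}
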